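\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\p}{\mathfrak p}
\newcommand{\mumax}{\mu_{\max}}
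\newcommand{\mumin}{\mu_{\min}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\nrd}{nrd}

\begin{document}

\title{On torus packets and embeddings of orders over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a global function field whose characteristic and constant field are large enough, we prove that adelic orbits of anisotropic tori of any rank equidistribute in any simply connected semisimple group, provided that no intermediate Lie algebra has small height. No splitting or maximality condition is imposed. We deduce a local--global principle for embeddings into orders of division algebras of every degree. We also show that the ternary representation conjecture of Chari--Smertnig--Voight holds in odd characteristic and fails in characteristic $2$.
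\end{abstract}

\maketitle

\section{Introduction}

Does a commutative order embed in a given order of a central simple algebra as soon as it does so locally? For indefinite algebras, strong approximation reduces this question to class field theory. For definite algebras, it is a question about the distribution of an adelic torus orbit. Chari--Smertnig--Voight \cite{CSV} meet it in proving that Bass quaternion orders over number rings are basic. They answer it by means of ternary quadratic forms, and they conjecture the statement that would be needed over function fields. Over these fields, definite algebras also exist in every higher degree, where no theta series or period formula is available. In this article, we treat the underlying equidistribution problem for tori of every rank in every simply connected semisimple group.

\subsection*{Setup}

Let $X$ be a smooth, projective, geometrically connected curve over $k=\F_q$, of characteristic $p$, with function field $F$ and adele ring $\A$. Let $G\subseteq\SL(V)$ be a simply connected semisimple $F$-group with Lie algebra $\fg$. Let $m$ be the invariant probability measure on $[G]=G(F)\backslash G(\A)$. Fix a vector bundle $\cV$ on $X$ with generic fiber $V$. For $x\in G(\A)$, let $x\cV$ be the bundle with completions $x_v\cV_v$.

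A \defi{packet} is a pair $(T,g)$, where $T\subseteq G$ is an anisotropic $F$-torus and $g\in G(\A)$. Its measure $\nu$ is the image in $[G]$ of the Haar probability measure on $T(F)\backslash T(\A)$ under $t\mapsto tg$. The torus spans an \'etale subalgebra $A_T\subseteq\End V$, which contains the sheaf of orders $\Lambda=A_T\cap\End(g\cV)$. Let $\fd$ be the discriminant divisor of $\Lambda$ over $\cO_X$, and put $\Delta=\deg\fd$.

The \defi{height} of a subspace $\fh\subseteq\fg$ is
\[ \hgt(\fh)=-\deg\bigl(\fh\cap\End(g\cV)\bigr). \]
We call the packet \defi{$\kappa$-generic} if $\hgt(\fh)\geq\kappa\Delta$ for every proper Lie $F$-subalgebra $\fh\subsetneq\fg$ containing $\ft=\Lie T$.

Finally, the packet has \defi{complexity at most $d$} if $\dim V\leq d$ and if, over a separable closure, the coroots of $G$ and the members of some basis of the cocharacter lattice of $T$ act on $V$ with weights in $[-d,d]$. This condition depends only on the geometric conjugacy class of $T$.

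\subsection*{Results}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $d$ there are constants $C_0,\eta>0$ with the following property. Let $0<\kappa\leq1$, and suppose that $p>4d$ and $q\geq C_0^{1/\kappa}$. Fix $G$, $V$, $\cV$, and a compact open subgroup $U\subseteq G(\A)$. Then every $\kappa$-generic packet of complexity at most $d$ with $\Delta$ sufficiently large satisfies
\[ \Bigl|\int f\,d\nu-\int f\,dm\Bigr|\leq q^{-\eta\kappa\Delta/\log\Delta} \]
for all functions $f$ on $[G]/U$ with $|f|\leq1$.
\end{theorem}

Shende--Tsimerman \cite{ST} state a general equidistribution conjecture for adelic orbits of subgroups, and they single out tori of low rank as lying beyond both dynamical and automorphic methods. They treat $\PGL_2$ over $\F_q(t)$. Their work and that of Sawin \cite{Sawin} settle the case of rank one tori in $\PGL_2\times\PGL_2$ over $\F_q(t)$, at level one and for $q>28^4$. For forms of $\PGL_2$, see also Altu\u{g}--Tsimerman \cite{AT} and Saettone \cite{Saettone}. Over number fields, the subject goes back to Linnik \cite{Linnik} and Duke \cite{Duke}. Einsiedler--Lindenstrauss--Michel--Venkatesh \cite{ELMV} treat cubic fields in $\PGL_3$, and recent preprints \cite{OpenAI} treat totally real fields of prime degree and primitive fields of degree $4$ and $6$ in $\PGL_n$.

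Some condition on heights is necessary, since packets inside a fixed closed orbit of a proper subgroup do not equidistribute. Nevertheless, Theorem \ref{thm:main} is not the full conjecture for tori: we need heights proportional to $\Delta$ rather than merely large, and we exclude small $p$ and $q$. The error term also falls just short of a power of $q^{-\Delta}$.

In the next two results, genericity is automatic.

\begin{corollary}\label{cor:roots}
If $p>4d$ and $q$ is large in terms of $d$, then packets of complexity at most $d$ for which $T$ is a maximal torus whose roots are all Galois conjugate equidistribute as $\Delta\to\infty$.
\end{corollary}

We call a field extension \defi{primitive} if it has no proper intermediate field.

\begin{theorem}\label{thm:joint}
Let $B_1,\dots,B_r$ be pairwise nonisomorphic central division $F$-algebras of degree $n\geq2$, with sheaves of $\cO_X$-orders $\cA_i$, and let $G=\prod_i\SL_1(B_i)$. Suppose that $p>4rn^2$ and that $q$ is large in terms of $r$ and $n$. Consider the packets $(T,g)$ in which $T$ is the diagonally embedded norm one torus of a primitive extension $K\supseteq F$ of degree $n$, embedded in each $B_i$, and in which $\Lambda=K\cap g_i\cA_ig_i^{-1}$ does not depend on $i$. These packets equidistribute in $[G]$ as the discriminant of $\Lambda$ grows, at the rate of Theorem \textup{\ref{thm:main}} with $\kappa=1/3$.
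\end{theorem}

For $r=1$, this is a function field form of the cocompact problem that \cite{ELMV} leaves open already in degree $3$. For $n=2$, it is an analogue of the simultaneous equidistribution conjecture of Michel--Venkatesh \cite{MV}, which has been proved over $\mathbb Q$ under splitting conditions \cite{EL,BBR}.

We now return to embeddings. Let $R\subseteq F$ be the ring of functions regular outside a finite nonempty set $\Sigma$ of places.

\begin{theorem}\label{thm:embed}
Let $\cO$ be an $R$-order in a central division $F$-algebra $B$ of degree $n$. Suppose that $p>4n^2$ and that $q$ is large in terms of $n$. Then for all but finitely many primitive extensions $K\supseteq F$ of degree $n$ that embed in $B$, an $R$-order $S\subseteq K$ embeds in $\cO$ if and only if $S_\p$ embeds in $\cO_\p$ for every prime $\p$ of $R$.
\end{theorem}

For $n=2$, Waldspurger's formula removes the restriction on $q$. This decides the function field case of \cite[Conjecture 6.1]{CSV}.

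\begin{theorem}\label{thm:ternary}
Let $Q$ be a nondegenerate ternary quadratic form over $R$ that is anisotropic at every $v\in\Sigma$. If $p$ is odd, then $Q$ represents every squarefree $a\in R$ of sufficiently large norm that it represents at every place. This statement is false for $R=\F_2[t]$.
\end{theorem}

Altu\u{g}--Tsimerman \cite{AT} proved the affirmative part for $R=\F_p[t]$ with $p\equiv1\pmod4$. Our proof of that part follows the familiar route through the Riemann hypothesis (compare \cite{Saettone}) and is independent of the rest of the article.

\subsection*{Outline}

Section \ref{sec:background} collects background. In section \ref{sec:slopes}, we parametrize pieces of a packet by a generalized Jacobian and bound the slopes of the associated bundles outside a subset of large codimension. The deformation argument there is modeled on that of Grauert--M\"ulich \cite{GM}; compare Landesman--Litt \cite{LL}. In section \ref{sec:upper}, B\'ezout's inequality turns this into a bound $\nu\leq C^\Delta m$ at all levels of degree up to a multiple of $\Delta$. This bound plays the role of Linnik's basic lemma. In section \ref{sec:amplify}, we overcome the factor $C^\Delta$ and prove Theorem \ref{thm:main}. We first average over torus translates, as in \cite{Linnik,Venkatesh}, and then repeatedly intersect a set with a translate of itself. Sections \ref{sec:orders} and \ref{sec:ternary} contain the remaining proofs.

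\section{Background}\label{sec:background}

Until the end of section \ref{sec:amplify}, we fix a $\kappa$-generic packet of complexity at most $d$ and assume $p>4d$. The letter $C$ denotes positive constants depending only on $d$. The letter $c$ denotes positive constants that may also depend on $X,G,V,\cV,U,\kappa$, but not on the packet or on the auxiliary divisor $D$ below. Both may change from line to line. We always assume that $\Delta$ is large, so that for instance $c\leq\Delta$. A bar denotes extension of constants to $\bar k$; thus $\bar F=F\bar k$.

\subsection*{Slopes}

Let $g_X$ be the genus of $X$ and $\omega$ its canonical bundle. Fix a line bundle $\cO(1)$ of degree one on $X$. For a vector bundle $\cM$, let $\mumax(\cM)$ and $\mumin(\cM)$ be its extreme Harder--Narasimhan slopes; these are unchanged by passing to $\bar k$. A step $\cM'$ of the Harder--Narasimhan filtration is the unique subbundle of its rank and degree. Its \defi{gap} is $\mumin(\cM')-\mumax(\cM/\cM')$.

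We have $H^1(\cM)=0$ if $\mumin(\cM)>2g_X-2$, and $\cM$ is globally generated if $\mumin(\cM)>2g_X-1$. Applying the second fact to twists of $\cM$ and $\cN^\vee$ gives
\begin{equation}\label{eqn:hom}
\mumax\bigl(\mathcal Hom(\cM,\cN)\bigr)\leq\mumax(\cN)-\mumin(\cM)+c.
\end{equation}
Also $h^0(\cM)\leq\operatorname{rk}(\cM)\bigl(\max\{\mumax(\cM),0\}+1\bigr)$, and $\mumin(\cM)\leq\mumin(\cN)$ whenever $\cM\subseteq\cN$ have the same rank.

\subsection*{Degrees}

The degree of an affine algebraic set is the sum of the degrees of its irreducible components. We use four standard facts \cite{Heintz,LR}.
\begin{itemize}
\item A subset of affine $N$-space defined by any number of equations of degree at most $e$ has degree at most $e^N$.
\item The closure of the image of a set under a linear projection has degree at most that of the set.
\item An irreducible variety of degree $e$ is cut out by equations of degree at most $e$.
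\item A closed subset of $\bar k^N$ of dimension $j$ and degree $e$ contains at most $eq^j$ points of $k^N$.
\end{itemize}

\begin{lemma}\label{lem:weights}
The group $G$ is cut out in $\End V$ by equations of degree at most $C$. Over any extension of $F$, a $\fg$-stable subspace of $V$ is $G$-stable, and a $\ft$-stable subspace of $V$ or of $\fg$ is $T$-stable.
\end{lemma}

\begin{proof}
Each root subgroup acts on $V$ by a polynomial of degree at most $d<p$, and hence by the exponential of a root vector. Since root subgroups generate $G$, this gives the claim about $\fg$. The big cell is parametrized by Laurent polynomials of degree at most $C$, so $\deg G\leq C$. Finally, two distinct weights of $T$ on $V$ or $\fg$ differ on some basis cocharacter by a nonzero integer of absolute value at most $4d<p$. Their differentials are therefore distinct.
\end{proof}

\subsection*{Integral models}

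Choose an effective divisor $D_0\neq0$ on $X$ such that the closure of $G$ in $\GL(\cV)$ is a semisimple group scheme away from $D_0$. For an effective divisor $D$ disjoint from $D_0$, put
\[ U(D)=\{u\in G(\A): u\cV=\cV\text{ and }u\equiv1\bmod D_0+D\}. \]
Enlarging $D_0$ and shrinking $U$, we may assume that $U=U(0)$. Then
\begin{equation}\label{eqn:index}
[U:U(D)]\leq C^{\deg D}q^{\dim G\deg D}.
\end{equation}
For $x\in G(\A)$, put $\fg_x=\fg\cap\End(x\cV)$. The degrees of $x\cV$ and $\fg_x$ do not depend on $x$, because $G$ has no characters.

Take the closure of $G$ in the congruence subgroup scheme of $\GL(g\cV)$ of level $D_0+D$, and let $\cG$ be its group smoothening \cite[\S7.1]{BLR}. It is a smooth affine model of $G$ whose integral points are $gU(D)g^{-1}$, and likewise over $\bar k$. Locally it is conjugate to the model for $g=1$. Hence there is a fixed divisor $D_1$ with
\begin{equation}\label{eqn:lie}
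\fg_g(-D-D_1)\subseteq\Lie\cG\subseteq\fg_g(-D).
\end{equation}
The stack $\Bun_\cG$ of $\cG$-torsors is a smooth algebraic stack \cite[Proposition 1]{Heinloth}. At a torsor $P$, its space of first-order deformations is $H^1(\operatorname{ad}P)$ and its dimension is $-\chi(\operatorname{ad}P)$.

\subsection*{Spectral gap}

Let $L^2_0\subseteq L^2([G])$ be the space of functions of mean zero, and write $(a\psi)(x)=\psi(xa)$.

\begin{prop}\label{prop:gap}
Let $v$ be a place outside $D_0$ at which $G$ is split. Let $a\in G(F_v)$ generate an unbounded subgroup in each $F$-simple factor of $G$. Then all $U_v$-invariant $\psi,\psi'\in L^2_0$ satisfy
\[ |\langle a\psi,\psi'\rangle|\leq2q_v^{-1/2}\|\psi\|_2\|\psi'\|_2. \]
\end{prop}

\begin{proof}
The space $L^2([G])$ is a tensor product over the $F$-simple factors, so we may assume that $G=\Res_{F'/F}G'$ with $G'$ absolutely almost simple. Choose $w\mid v$ such that $a_w$ lies outside the hyperspecial subgroup of $G'(F'_w)$. It suffices to bound the Hecke operator of $a_w$, since those of the other components are contractions. By strong approximation \cite{Prasad}, the space $L^2_0$ has no nonzero $G'(F'_w)$-invariant vector.

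Suppose that $G'$ has rank at least two. Then \cite[Theorem 1.1]{Oh} bounds the spherical matrix coefficients of any such representation by the Harish-Chandra function of $\PGL_2$, evaluated at the highest root of the Cartan projection of $a_w$. This value is at most $(j+1)q_v^{-j/2}$ for some $j\geq1$, and so at most $2q_v^{-1/2}$. If $G'$ has rank one, the same bound holds because $L^2_0$ is tempered at $w$, by the Jacquet--Langlands correspondence \cite{JL} and the Ramanujan conjecture for $\GL_2$ \cite{Drinfeld}.
\end{proof}

\section{Slopes along a packet}\label{sec:slopes}

In this section, we attach to the packet a family of bundles over a generalized Jacobian, and we bound the slopes in this family. Fix an effective divisor $D$, disjoint from $D_0$, with $\deg D\leq\Delta$.

\subsection*{Setup}

Let $K_0$ be the compositum of the splitting field of $T$ and the smallest extension over which $G$ becomes an inner form. Its Galois group embeds in $S_d\times S_d$. It is therefore tame, and it is unramified outside $D_0+\fd$, so its genus is at most $C\Delta$.

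Let $\chi_1,\dots,\chi_\rho$ be a basis of cocharacters of $T$ with weights in $[-d,d]$. Put $K=K_0^\rho$ and $n_K=[K:F]\leq C$, and define
\[ \varphi\colon\Res_{K/F}\Gm\to T,\qquad(t_i)_i\mapsto\prod_i\Nm_{K_0/F}\chi_i(t_i). \]
The differential of $\varphi$ is surjective. The eigenvalues of $\varphi(t)$ on $V$ have the form
\begin{equation}\label{eqn:eigen}
\prod_{\sigma\colon K\to F^{\mathrm{sep}}}\sigma(t)^{j_\sigma},\qquad\text{where }|j_\sigma|\leq d\text{ and }\sum_\sigma j_\sigma=0.
\end{equation}
The last condition holds because $T$ is anisotropic.

Let $\pi\colon Z\to X$ be the normalization of $X$ in $K$; the curve $Z$ need not be connected. Put $\fm=D_0+D+\fd$, and let $\cR$ be the congruence subgroup scheme of $\Res_{Z/X}\Gm$ of level $\fm$. The maximal order of $A_T$ lies in the trace dual of $\Lambda$, and hence in $\Lambda(\fd)$. So \eqref{eqn:eigen} shows that $\varphi$ maps integral points of $\cR$ to integral points of $\cG$, also over $\bar k$. As $\cR$ is smooth, $\varphi$ extends to a homomorphism $\cR\to\cG$ \cite[\S1.7]{BT}.

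An $\cR$-torsor is a line bundle on $Z$ trivialized along $\pi^*\fm$. Choose $N\leq C\Delta$ larger than $\deg\pi^*\fm$ plus twice the genus of each component of $\bar Z$. Let $J$ be the variety of $\cR$-torsors of degree $N$ on each component of $\bar Z$. It is a torsor, defined over $k$, under the generalized Jacobian $J^0$. This is a smooth connected commutative group with tangent space $H^1(X,\Lie\cR)$ and dimension at most $C\Delta$ \cite[Chapter V]{Serre}. We obtain a morphism
\[ \Psi\colon J\to\Bun_\cG. \]
If $L\in J(\bar k)$ is represented by an idele $t$, put
\[ \cV_L=\varphi(t)g\cV,\qquad\fg_L=\fg\cap\End(\cV_L),\qquad\cQ_L=\fg_L/(\ft\cap\fg_L). \]
These bundles are associated to the universal $\cR$-torsor, so they form families over $J$. In the rest of this section we work over $\bar k$.

\begin{lemma}\label{lem:degree}
Let $W$ be a $T$-stable $\bar F$-subspace of $\bar V$ or $\bar\fg$. The degree of its intersection with $\cV_L$ or $\fg_L$ does not depend on $L\in J$. If $W\subseteq\bar\fg$ is defined over $F$, then this degree is $-\hgt(W)$.
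\end{lemma}

\begin{proof}
Passing from $g$ to $\varphi(t)g$ changes the degree, up to sign, by the degree of the idele $\det(\varphi(t)|W)$. The character $\det(\varphi|W)$ is a product of powers of the norms from the components of $\bar Z$, so this change is constant on $J$. If $W$ is defined over $F$, then the character is trivial, because $T$ is anisotropic.
\end{proof}

\subsection*{The general member}

\begin{lemma}\label{lem:GM}
Let $\cM_L$ be either $\cV_L$ or $\cQ_L$. For $L$ in a dense open subset of $J$, every Harder--Narasimhan step of $\cM_L$ with gap greater than $2g_X+1$ has a generic fiber that is $T$-stable and defined over $F$.
\end{lemma}

\begin{proof}
Take $L$ in the open set where $h^0(\cM_L(-j))$ is minimal for every $j$. Only finitely many $j$ impose a condition, since the family is bounded. Let
\[ \sigma\in H^0(\cM_L(-j)),\qquad\tau\in H^0(\cM_L^\vee\otimes\omega(j)). \]
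By Grauert's theorem, $\sigma$ extends to a neighborhood of $L$ in $J$. The obstruction to extending it in the tangent direction $\xi\in H^1(\Lie\cR)$ is the cup product $\xi\cup\sigma\in H^1(\cM_L(-j))$, which therefore vanishes. Thus the homomorphism
\[ \Lie\cR\to\omega,\qquad y\mapsto\tau(y\sigma) \]
induces zero on $H^1$. By Serre duality it is zero. Since $d\varphi$ is generically onto $\ft$, we conclude that $\tau(\ft\sigma)=0$.

Now let $\cM'$ be a step with gap greater than $2g_X+1$. Choose an integer $j$ with
\[ \mumax(\cM_L/\cM')+1<j<\mumin(\cM')-2g_X+1. \]
Then $\cM'(-j)$ and $(\cM_L/\cM')^\vee\otimes\omega(j)$ are globally generated. Taking $\sigma$ and $\tau$ among their sections, we find that the generic fiber $W$ of $\cM'$ is $\ft$-stable. It is $T$-stable by Lemma \ref{lem:weights}.

By Lemma \ref{lem:degree}, each conjugate of $W$ under $\operatorname{Gal}(\bar k/k)$ cuts out a subbundle of $\cM_L$ with the same rank and degree as $\cM'$. So each conjugate equals $W$.
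\end{proof}

\begin{prop}\label{prop:general}
For $L$ in a dense open subset of $J$, we have $\mumin(\cV_L)\geq-c$ and $\mumin(\cQ_L)\geq\kappa\Delta/C-c$.
\end{prop}

\begin{proof}
Take $L$ as in Lemma \ref{lem:GM}, for both families. Suppose that $\mumax(\cV_L)-\mumin(\cV_L)$ exceeds a sufficiently large $c$. Since $\deg\cV_L=\deg\cV$, some step $\cW$ then has both large gap and large degree. Its generic fiber $W$ is $T$-stable and defined over $F$. It is not $G$-stable, for otherwise $\deg\cW=\deg(W\cap\cV)$ would be bounded. By Lemma \ref{lem:weights}, the stabilizer $\fh\subseteq\fg$ of $W$ is a proper subalgebra containing $\ft$.

The bundle $\fh\cap\fg_L$ is the kernel of $\fg_L\to\mathcal Hom(\cW,\cV_L/\cW)$, and the target has $\mumax\leq0$ by \eqref{eqn:hom}. Hence $\hgt(\fh)\leq-\deg\fg_L\leq c$, contradicting genericity. This proves the first bound. It also shows that $\mumax(\fg_L)\leq c$, and so $\mumin(\fg_L)\geq-c$.

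For the second bound, let $h=\max\{\mumin(\cQ_L),0\}$. Consider the last proper step of $\cQ_L$ with gap greater than $2g_X+1$, or zero if there is none. Let $\cW\subsetneq\fg_L$ be its preimage. The generic fiber $W$ of $\cW$ is defined over $F$, contains $\ft$, and is $T$-stable. All later gaps are small, so $\mumax(\fg_L/\cW)\leq h+c$. Consequently
\[ \deg\cW\geq-Ch-c,\qquad\mumin(\cW)\geq-Ch-c, \]
where the second inequality uses $\mumax(\fg_L)\leq c$.

The normalizer of $W$ is a subalgebra containing $\ft$. It is the generic fiber of the kernel of $\fg_L\to\mathcal Hom(\cW,\fg_L/\cW)$, so by \eqref{eqn:hom} its height is at most $Ch+c$. Either this normalizer is proper, or $W$ is an ideal and hence itself a proper subalgebra. In both cases genericity gives $\kappa\Delta\leq Ch+c$.
\end{proof}

\subsection*{Special members}

The group structure lets us pass from the general member to an arbitrary subvariety.

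\begin{prop}\label{prop:codim}
Every irreducible locally closed subset $S\subseteq J$ of codimension $e$ contains a point $L$ with
\[ \mumin(\cV_L)\geq-Ce-c,\qquad\mumin(\cQ_L)\geq\kappa\Delta/C-Ce-c. \]
\end{prop}

\begin{proof}
Let $\Gamma\subseteq J^0$ be the set of classes $\sum_i(P_i-P_i')$, where $P_i,P_i'$ are points of the $i$th component of $\bar Z$ outside $\pi^*\fm$. This set is irreducible and symmetric, contains $0$, and generates $J^0(\bar k)$. So for every irreducible closed $S'\subsetneq J$, the closure of $S'+\Gamma$ has larger dimension than $S'$. It follows that $S+\Gamma+\dots+\Gamma$, with $e$ copies of $\Gamma$, is dense. In particular, it meets the open set of Proposition \ref{prop:general}.

It remains to bound the effect of one point $P$. Let $t$ be a uniformizer at $P$. The order $\Lambda$ is maximal at $\pi(P)$, so by \eqref{eqn:eigen} the operators $\varphi(t)^{\pm1}$ have poles of order at most $d$ there. Translating $L$ by an element of $\Gamma$ therefore changes $\mumin(\cV_L)$ and $\mumin(\cQ_L)$ by at most $C$.
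\end{proof}

Taking $S$ to be a point, and removing the at most $C\Delta$ points of a divisor representing it, we obtain in particular
\begin{equation}\label{eqn:crude}
\mumin(g\cV)\geq-C\Delta.
\end{equation}

\begin{prop}\label{prop:fibers}
There is $\delta\in(0,1]$, depending only on $d$, with the following property. If $\deg D\leq\delta\kappa\Delta$, then the preimage under $\Psi$ of any isomorphism class in $\Bun_\cG(\bar k)$ has codimension at least $\dim G\deg D-c$ in $J$.
\end{prop}

\begin{proof}
The differential of $\Psi$ at $L$ is the map $H^1(\Lie\cR)\to H^1(\operatorname{ad}\Psi(L))$. Its cokernel is $H^1$ of the cokernel of $\Lie\cR\to\operatorname{ad}\Psi(L)$. By \eqref{eqn:lie}, this sheaf modulo torsion contains $\cQ_L(-D-D_1)$ as a subsheaf of full rank. Therefore $\Psi$ is smooth at $L$ whenever $\mumin(\cQ_L)>\deg D+c$.

By Proposition \ref{prop:codim}, a component of the nonsmooth locus has codimension $e$ satisfying $Ce\geq\kappa\Delta/C-\deg D-c$. For $\delta$ small enough, this gives $e\geq\dim G\deg D$.

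On the smooth locus, the preimage of an isomorphism class has the same codimension as the class itself. This is at least the local dimension of $\Bun_\cG$, which is at least $\dim G\deg D-c$ by \eqref{eqn:lie} and Riemann--Roch.
\end{proof}

\section{An upper bound for the packet measure}\label{sec:upper}

We now convert dimensions into point counts. We keep the notation of section \ref{sec:slopes}, and we put $s(x)=\max\{-\mumin(x\cV),0\}$ for $x\in[G]$.

\subsection*{Divisors}

Let $Y$ be the variety of effective divisors $E$ on $Z$ that are disjoint from $\pi^*\fm$ and have degree $N$ on each geometric component. Let $t_E$ be an idele that generates the ideal of $E$ at the points of $E$ and is $1$ elsewhere. Put $x_E=\varphi(t_E)$. We choose signs so that $t_E$ represents the class of $E$ in $J$.

By Riemann--Roch, $Y\to J$ is a bundle of affine spaces. A connected commutative group of dimension $j$ over $k$ has at least $(\sqrt q-1)^{2j}$ rational points, as one checks for abelian varieties, tori, and unipotent groups. With Lang's theorem, this gives
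\begin{equation}\label{eqn:Y}
\#Y(k)\geq C^{-\Delta}q^{\dim Y}.
\end{equation}

\begin{lemma}\label{lem:count}
Let $Y'\subseteq Y(\bar k)$ be one of the following sets:
\begin{enumerate}[\upshape(i)]
\item the set of $E$ with $\Hom(x_Eg\cV,\cO(-j))\neq0$, for some fixed $j\geq0$; or
\item the set of $E$ with $x_Eg\in G(\bar F)\,x\,\bar U(D)$, for some fixed $x\in G(\A)$.
\end{enumerate}
Put $s=0$ in case \textup{(i)} and $s=s(x)$ in case \textup{(ii)}. If $Y'$ lies in a closed subset of $Y$ of dimension $e$, then $\#(Y'\cap Y(k))\leq C^{\Delta+s}q^e$.
\end{lemma}

\begin{proof}
Let $\cW=\cO(-j)$ in case (i) and $\cW=x\cV$ in case (ii). In both cases, membership in $Y'$ asserts that there is a homomorphism $\ell\colon x_Eg\cV\to\cW$ of a certain kind. We express this by equations of bounded degree in few unknowns.

At most $C^\Delta$ divisors $E\in Y(k)$ have a given image $\pi_*E$, and there are at most $c$ choices for the class $M$ of $\pi_*E$. Fix $M$. It suffices to count the $k$-rational sections $r$ of $M$ whose divisor is $\pi_*E$ for some $E\in Y'$.

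Choose $N_1\leq C\Delta$ so large that, for every $E$, some section $a$ of $\pi^*\cO(N_1)$ has divisor equal to $E$ above the support of $\pi_*E$. This is possible by Riemann--Roch. By \eqref{eqn:eigen},
\[ \Phi(a)=\Nm(a)^d\varphi(a) \]
is a homogeneous polynomial in $a$ of degree $dn_K$, and its eigenvalues are integral. It is therefore a section of $\End(g\cV)\otimes\cO(\fd)(dn_KN_1)$.

Put $\mathcal H=\mathcal Hom(g\cV,\cW)$, and take as unknowns the sections over $\bar k$
\begin{gather*}
r\in H^0(M),\qquad a\in H^0(\pi^*\cO(N_1)),\qquad w\in H^0(M^{-1}(n_KN_1)),\\
\ell_1\in H^0(\mathcal H\otimes M^d),\qquad\ell_2\in H^0(\mathcal H\otimes M^{-d}\otimes\cO(\fd)(dn_KN_1)).
\end{gather*}
By \eqref{eqn:hom} and \eqref{eqn:crude}, these spaces have total dimension at most $C(\Delta+s)$. Impose the equations
\[ \Nm(a)=rw,\qquad\ell_1\Phi(a)=r^{2d}\ell_2. \]
In case (ii), impose also the homogenized equations expressing $\ell_1/r^d\in G(\bar F)$, and the congruence $x^{-1}\ell_1g\equiv r^d\pmod{D_0+D}$. By Lemma \ref{lem:weights}, all of these are equations of degree at most $C$ in the coordinates of the unknowns. The solution set thus has degree at most $C^{\Delta+s}$.

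Now restrict to the open subset of solutions on which
\begin{itemize}
\item $\ell_1\neq0$, and $r$ has no zero in common with $w$ or with $\fm$; and
\item the scheme $E=\{a=\pi^*r=0\}$ has length at most $N$ on each component of $\bar Z$.
\end{itemize}
On this subset, $E$ is the part of the divisor of $a$ that lies above the zeros of $r$. So $\pi_*E$ is the divisor of $r$, and $E\in Y$.

Put $\ell=\ell_1/r^d$. Away from the zeros of $r$, it maps $g\cV=x_Eg\cV$ into $\cW$. At a zero of $r$, we have $x_Eg\cV=\varphi(a)g\cV$, and $\ell\varphi(a)=\ell_2/w^d$ is regular on $g\cV$. So $\ell\in\Hom(x_Eg\cV,\cW)$. In case (ii), the element $x^{-1}\ell x_Eg$ is integral, has determinant one, and satisfies the required congruence. Hence $E\in Y'$ in both cases.

Conversely, let $E\in Y'$ have $\pi_*E$ in the class $M$, and let $\ell$ be a corresponding homomorphism. Choose $r$ and $a$ as above. Since $r^dx_E^{-1}$ is integral, $\ell_1=r^d\ell$ is regular on $g\cV$. The two equations then define regular sections $w$ and $\ell_2$, and we obtain a point of the open subset.

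The sections $r$ to be counted thus lie in the projection of our open subset. The closure of this projection has degree at most $C^{\Delta+s}$. It has dimension at most $e+1$, because $E$ determines $r$ up to a scalar. So it has at most $C^{\Delta+s}q^{e+1}$ rational points, and the extra factor $q$ is absorbed since $\Delta$ is large.
\end{proof}

\subsection*{The bound}

\begin{prop}\label{prop:upper}
There are a constant $C_1>1$, depending only on $d$, and a $U$-invariant set $\Omega\subseteq[G]$ with $\nu(\Omega)\geq1-2^{-\Delta}$, such that
\[ \nu(A)\leq C_1^\Delta\,m(A) \]
whenever $A\subseteq\Omega$ is $U(D)$-invariant and $\deg D\leq\delta\kappa\Delta$.
\end{prop}

\begin{proof}
By invariance of Haar measure, every $U(D)$-invariant set $A$ satisfies
\[ \nu(A)=\int_{T(F)\backslash T(\A)}\frac{\#\{E\in Y(k):x_Etg\in A\}}{\#Y(k)}\,dt. \]
Replacing $g$ by $tg$ changes neither $\Lambda$ nor the heights of $T$-stable subspaces. So it suffices to bound the integrand at $t=1$, uniformly in the packet.

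First take $D=0$. If $s(x_Eg)\geq j+c$, then $E$ lies in the closed set (i) of Lemma \ref{lem:count}, by Riemann--Roch. On that set we have $\mumin(x_Eg\cV)\leq-j$, so its codimension is at least $j/C-c$ by Proposition \ref{prop:codim}. Lemma \ref{lem:count} and \eqref{eqn:Y} now give
\[ \nu\{x:s(x)\geq j+c\}\leq C^\Delta q^{-j/C}. \]
We can therefore choose $s_0\leq C\Delta/\log q$ such that $\Omega=\{x:s(x)\leq s_0\}$ has $\nu(\Omega)\geq1-2^{-\Delta}$.

Next let $A=G(F)xU(D)$ with $x\in\Omega$. All $E$ in the set (ii) of Lemma \ref{lem:count} give isomorphic $\cG$-torsors. By Proposition \ref{prop:fibers}, Lemma \ref{lem:count}, and \eqref{eqn:Y},
\[ \nu(A)\leq C^\Delta q^{-\dim G\deg D}. \]
On the other hand, the group $G(F)\cap xUx^{-1}$ lies in $H^0(\End(x\cV))$. Its order is thus at most $q^{Cs_0+c}\leq C^\Delta$. Together with \eqref{eqn:index}, this gives
\[ m(A)\geq C^{-\Delta}q^{-\dim G\deg D}. \]
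Summing over double cosets proves the proposition.
\end{proof}

\section{From upper bounds to equidistribution}\label{sec:amplify}

In this section, we show that a failure of equidistribution produces a set that violates Proposition \ref{prop:upper}.

\subsection*{Split places}

The torus $T$ projects nontrivially to every $F$-simple factor of $G$. Otherwise, the Lie algebra of the product of the other factors would contain $\ft$ and have bounded height. There are fewer than $d$ factors, so some cocharacter $\chi=\sum_ij_i\chi_i$ with $0\leq j_i\leq d$ is nontrivial in all of them. Its weights lie in $[-d^3,d^3]$.

Call a place $v$ \defi{good} if it lies outside $D_0+\fd$ and splits completely in $K_0$. At a good place, $G$ is split. Choose an embedding $K_0\subseteq F_v$ and a uniformizer $\varpi_v$, and put
\[ a_v=g_v^{-1}\chi(\varpi_v)g_v\in G(F_v). \]
The measure $\nu$ is invariant under right translation by $a_v$, and Proposition \ref{prop:gap} applies to $a_v$.

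Since $\Lambda_v$ is maximal, $a_v^{\pm1}$ has a pole of order at most $d^3$ on $\cV_v$. So if $\psi$ is $U(D)$-invariant and $v$ lies outside $D$, then $a_v^{\pm1}\psi$ is invariant under $U(D+2d^3v)$.

Let $k_0\leq C$ be the degree over $k$ of the constant field of $K_0$.

\begin{lemma}\label{lem:primes}
If $k_0\mid h$ and $q^h\geq\Delta^4$, then there are at least $q^{h/2}$ good places of degree $h$.
\end{lemma}

\begin{proof}
By Weil's theorem, $K_0$ has at least $q^h/h-c\Delta q^{h/2}$ places with residue field of size $q^h$. At most $c\Delta q^{h/2}$ of them lie over $D_0+\fd$ or over a place of smaller degree. The others lie over good places of degree $h$, with at most $C$ over each. As $\Delta\leq q^{h/4}$ and $\Delta$ is large, the claim follows.
\end{proof}

\subsection*{Proof of theorem}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
Put $\psi_0=(f-\int f\,dm)/2$, so that $\psi_0\in L^2_0$ and $|\psi_0|\leq1$. Let $h$ be the least multiple of $k_0$ with $q^h\geq\Delta^4$. Set
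\[ l=\Bigl\lfloor\frac{\delta\kappa\Delta}{4d^3h}\Bigr\rfloor,\qquad b_0=(2/3)^{l/5}. \]
As $\Delta$ is large, we have $2^{-\Delta}\leq b_0\leq\Delta^{-1}$, and $8b_0\leq q^{-\eta\kappa\Delta/\log\Delta}$ for some $\eta>0$ depending only on $d$. It therefore suffices to derive a contradiction from the assumption $|\int\psi_0\,d\nu|\geq4b_0$.

We construct sets $\Omega\supseteq A_0\supseteq A_1\supseteq\cdots$ such that
\begin{equation}\label{eqn:induct}
\nu(A_j)\geq b_j,\qquad m(A_j)\leq b_j^2/8,\qquad\text{where }b_{j+1}=b_j^2/2.
\end{equation}

To construct $A_0$, choose distinct good places $v_1,\dots,v_l$ of degree $h$, and put
\[ \psi_i=(\psi_{i-1}+a_{v_i}\psi_{i-1})/2. \]
The function $\psi_{i-1}$ is $U_{v_i}$-invariant, so Proposition \ref{prop:gap} gives $\|\psi_i\|_2^2\leq\frac23\|\psi_{i-1}\|_2^2$. Thus $\|\psi_l\|_2^2\leq b_0^5$, while $|\psi_l|\leq1$ and $\int\psi_l\,d\nu=\int\psi_0\,d\nu$. The set where $|\psi_l|\geq2b_0$ therefore has $\nu$-measure at least $2b_0$ and $m$-measure at most $b_0^3/4$. Its intersection $A_0$ with $\Omega$ satisfies \eqref{eqn:induct}. It is $U(D)$-invariant for a divisor $D$ of degree $2d^3lh\leq\delta\kappa\Delta/2$.

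Suppose that $A_j$ has been constructed. Let $h_j$ be the least multiple of $k_0$ with $q^{h_j}\geq b_j^{-5}$. We have used $l+2j$ places so far. By Lemma \ref{lem:primes}, there is a set $\mathcal P$ of at least $2/b_j$ unused good places of degree $h_j$. By the Cauchy--Schwarz inequality and the invariance of $\nu$,
\[ \sum_{v,v'\in\mathcal P}\nu(A_ja_v^{-1}\cap A_ja_{v'}^{-1})\geq(\#\mathcal P)^2\nu(A_j)^2. \]
The diagonal terms contribute at most half of the right-hand side. Hence, for some $v\neq v'$, the set
\[ A_{j+1}=A_j\cap A_ja_{v'}^{-1}a_v \]
has $\nu(A_{j+1})\geq b_j^2/2$. Both $1_{A_j}$ and $a_{v'}1_{A_j}$ are $U_v$-invariant. So Proposition \ref{prop:gap} gives
\[ m(A_{j+1})=\langle a_v1_{A_j},a_{v'}1_{A_j}\rangle\leq m(A_j)^2+2b_j^{5/2}m(A_j)\leq2(b_j^2/8)^2=b_{j+1}^2/8. \]
This completes the construction. Passing from $A_j$ to $A_{j+1}$ increases the degree of the level by $4d^3h_j$.

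Stop at the first $j$ with $b_j\leq C_1^{-\Delta}$. The numbers $\log(1/b_i)$ at least double at each step. Thus $j\leq c\log\Delta$ and $\sum_{i<j}\log(1/b_i)\leq2\Delta\log C_1$. It follows that $A_j$ is $U(D)$-invariant, where
\[ \deg D\leq\frac{\delta\kappa\Delta}2+\frac{40d^3\log C_1}{\log q}\,\Delta+c\log\Delta. \]
If $q\geq C_0^{1/\kappa}$ with $C_0=C_1^{160d^3/\delta}$, this is at most $\delta\kappa\Delta$. Proposition \ref{prop:upper} then yields
\[ b_j\leq\nu(A_j)\leq C_1^\Delta b_j^2/8\leq b_j/8, \]
which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:roots}}]
By Lemma \ref{lem:weights}, an $F$-subalgebra containing $\ft$ is the sum of $\ft$ and a Galois-stable set of root spaces. So the only proper one is $\ft$.

The order $\Lambda$ is reduced, so $H^0(\Lambda(-1))=0$ and $\mumax(\Lambda)\leq c$. Hence $(\ft\cap\Lambda)(j)$ and $\cO(j)$ are globally generated for some $0\leq j\leq\hgt(\ft)+c$. Distinct weights have distinct differentials, so products of at most $d$ elements of $\ft$ span $A_T$. Therefore $\Lambda(dj)$ is generically generated by global sections, and $\Delta=-2\deg\Lambda\leq2d^2j$. For large $\Delta$, the packet is thus $1/(3d^2)$-generic.
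\end{proof}

\section{Orders in division algebras}\label{sec:orders}

In this section, we check genericity for division algebras and deduce the embedding theorem.

\begin{lemma}\label{lem:primitive}
Let $K$ be a primitive maximal subfield of a central simple $F$-algebra $B$ of degree $n$, where $p>n$. Then the only Lie subalgebras of $B$ containing $K$ are $K$ and $B$.
\end{lemma}

\begin{proof}
Over a separable closure, identify $K$ with the diagonal matrices. Since $p$ is odd, the roots are distinct linear forms on $K$. So a Lie subalgebra containing $K$ is spanned by matrix units $e_{ij}$. The pairs $(i,j)$ that occur form a reflexive, transitive, Galois-stable relation.

The Galois group is transitive on the indices, so the sets $I_i=\{j:(i,j)\text{ occurs}\}$ all have the same size. If $j\in I_i$, then $I_j\subseteq I_i$, so $I_j=I_i$. The relation is thus an equivalence relation. By primitivity, it has one class or $n$ classes.
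\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:joint}}]
Let $G$ act on $V=\bigoplus_iB_i$ by left multiplication, and take $\cV=\bigoplus_i\cA_i$. The packets have complexity at most $rn^2$. We have $A_T=K$, and the order attached to the packet is $\Lambda$. Write $\fg=\bigoplus_i\fg_i$, where $\fg_i\subseteq B_i$ is the simple Lie algebra of elements of trace zero. Let $\fh\subsetneq\fg$ be a subalgebra containing $\ft$.

Suppose first that $\fh$ surjects onto every $\fg_i$. By Goursat's lemma, its image in some $\fg_i\oplus\fg_j$ is the graph of an isomorphism $\theta$. This isomorphism is the identity on the elements of trace zero in $K$. Over a separable closure, it therefore has the form $e_{ab}\mapsto u_{ab}e_{ab}$ with $u_{ab}u_{bc}=u_{ac}$ and $u_{ab}u_{ba}=1$. So $\theta$ is conjugation by a diagonal matrix. Its extension to $B_i=F\oplus\fg_i\to F\oplus\fg_j=B_j$ is then an algebra isomorphism, contrary to hypothesis.

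Thus the image of $\fh$ in some $\fg_i$ is proper. By Lemma \ref{lem:primitive}, this image is the trace zero part of $K$. The projection therefore maps $\fh\cap\fg_g$ onto a full rank subsheaf of the trace zero part $\Lambda^0$ of $\Lambda$. As $p\nmid n$, we have $\Lambda=\cO_X\oplus\Lambda^0$, so $\deg\Lambda^0=-\Delta/2$. The kernel of the projection has degree at most $c$, because $[G]$ is compact and so $\mumax(\fg_g)\leq c$. Hence $\hgt(\fh)\geq\Delta/2-c$, and Theorem \ref{thm:main} applies with $\kappa=1/3$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:embed}}]
Only the passage from local to global embeddings needs proof. Extend $\cO$ to a sheaf of orders $\cA$ on $X$, put $\widehat\cA=\prod_v\cA_v$, and view $K$ as a subfield of $B$. By the Skolem--Noether theorem, there is $g\in B_\A^\times$ with $S_\p\subseteq g_\p\cO_\p g_\p^{-1}$ for all $\p$.

By class field theory, the subgroup $F^\times\Nm(\A_K^\times)\nrd(\widehat\cA^\times)\subseteq\A^\times$ corresponds to an abelian subextension of $K$ whose conductor is bounded in terms of $\cA$. There are only finitely many tame extensions of degree $n$ with bounded discriminant, and $K$ is primitive. After discarding finitely many $K$, we may thus assume that this subgroup is all of $\A^\times$.

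Since $\nrd(B^\times)=F^\times$, there are $\beta\in B^\times$, $t\in\A_K^\times$, and $u\in\widehat\cA^\times$ with $\nrd(\beta tgu)=1$. Replacing $g$ by $\beta tgu$ and conjugating $K$ by $\beta$, we may assume that $g\in G(\A)$, where $G=\SL_1(B)$.

The discriminant of $K\cap g\cA g^{-1}$ is divisible by that of $K$. So for all but finitely many $K$, Theorem \ref{thm:joint} with $r=1$ shows that the packet meets $G(F)(G(\A)\cap\widehat\cA^\times)$. That is, $tg=\gamma u$ for some $t\in T(\A)$, $\gamma\in G(F)$, and $u\in\widehat\cA^\times$. Then $\gamma^{-1}S\gamma\subseteq\cO$.
\end{proof}

\section{Ternary quadratic forms}\label{sec:ternary}

We conclude with the conjecture of \cite{CSV}.

\begin{proof}[Proof of Theorem \textup{\ref{thm:ternary}}, $p$ odd]
Identify the quadratic space with $(B^0,\lambda\nrd)$, where $B^0$ is the trace zero part of a quaternion division algebra $B$ and $\lambda\in F^\times$. Let $M\subseteq B^0$ be the given lattice. The group $H=B^\times/F^\times$ acts by conjugation. Choose a compact open subgroup $U=\prod_vU_v\subseteq H(\A)$ preserving every $M_\p$. Choose also a finite set of places $\Sigma'\supseteq\Sigma$ outside which $\lambda$ is a unit, $M_v$ is the trace zero part of a matrix ring over $\cO_v$, and $U_v=\PGL_2(\cO_v)$.

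Let $a$ be squarefree and locally represented. By the Hasse--Minkowski theorem, $a=Q(x)$ for some $x\in B^0$. By Witt's theorem, there is $g\in H(\A)$ with $g_\p^{-1}xg_\p\in M_\p$ for all $\p$. Put $K=F(x)$, and let $\Delta$ be the degree of its discriminant; it grows with the norm of $a$.

At places of $\Sigma'\setminus\Sigma$, the element $a$ lies in one of finitely many classes modulo squares of units. At places of $\Sigma$, it lies in one of finitely many square classes. We may therefore choose $g$ so that $g_v^{-1}K_vg_v$ belongs to a fixed finite set for each $v\in\Sigma'$. For $v\notin\Sigma'$, the element $g_v^{-1}xg_v$ generates the maximal order of $g_v^{-1}K_vg_v$.

Let $\nu$ be the probability measure on the orbit $\A_K^\times g$ in $H(F)\backslash H(\A)$. If this orbit meets $H(F)U$, then $Q$ represents $a$. So it suffices to show that $\int f\,d\nu\to0$ for $f$ in a basis of the finite-dimensional space of $U$-invariant functions of mean zero. Let $\varsigma$ be the quadratic character of $K$. For a character $f$, the integral vanishes unless $f=\varsigma\circ\nrd$, which happens for only finitely many $K$.

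Otherwise we may take $f$ to be a pure tensor in a representation whose Jacquet--Langlands transfer $\Pi$ is cuspidal. Waldspurger's formula \cite[Theorem 0.1]{CW} gives
\[ \Bigl|\int f\,d\nu\Bigr|^2\ll_f\frac{|L(1/2,\Pi\otimes\varsigma)|}{L(1,\varsigma)^2}\prod_v|\alpha_v|. \]
Here $\alpha_v$ is the integral over $K_v^\times/F_v^\times$ of the matrix coefficient of $g_vf_v$, normalized by local $L$-factors and taken with respect to the local Tamagawa measure.

For $v\in\Sigma'$, the number $\alpha_v$ takes finitely many values. For $v\notin\Sigma'$ unramified in $K$, the factor is the unramified one, normalized to be $1$. For $v\notin\Sigma'$ ramified in $K$, the local torus is compact of volume $O(q_v^{-1/2})$, and the local $L$-factors are bounded above and below. Hence $\prod_v|\alpha_v|\leq q^{-\Delta/2+o(\Delta)}$.

By \cite{Drinfeld,Deligne}, each of $L(s,\Pi\otimes\varsigma)$ and $L(s,\varsigma)$ is a product of $O(\Delta)$ factors $1-z_iq^{1/2-s}$ with $|z_i|=1$. Comparing with the Euler product gives $\sum_iz_i^j=O(q^{j/2})$ for $j\geq1$, uniformly in $K$. On the unit circle, the functions $\log|1-z|$ and $-\log|1-zq^{-1/2}|$ are majorized by trigonometric polynomials of arbitrarily small mean. It follows that $|L(1/2,\Pi\otimes\varsigma)|$ and $L(1,\varsigma)^{-1}$ are at most $q^{o(\Delta)}$. Thus $|\int f\,d\nu|\leq q^{-\Delta/4+o(\Delta)}$.
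\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:ternary}}, $R={\F_2[t]}$]
Let $b=t^3+t+1$ and
\[ Q(x,y,z)=x^2+b\,(y^2+yz+z^2). \]
This form has half-discriminant $b^2\neq0$, so it is nondegenerate. The binary form $y^2+yz+z^2$ is the norm from the constant field extension $\F_4(t)$. At $\infty$, its nonzero values are exactly the elements of even degree. So $Q$ is anisotropic there, and $Q$ represents $t$ over $F_\infty$.

At each prime $\p$, the norm form represents every unit of $R_\p$. If $\p\nmid b$, choose $x\in\{0,1\}$ such that $t+x^2$ is a unit. If $\p=(b)$, choose $x\in R$ with $x^2\equiv t\pmod b$; then $b$ divides $t+x^2$ exactly once, because $t+x^2$ has derivative $1$. So $Q$ represents $t$ at every place. It does not represent $t$ over $R$, since $\deg Q(x,y,z)\geq3$ unless $y=z=0$.

Finally, $Q(x+e,y,z)=Q(x,y,z)+e^2$ for all $e\in R$. Each of the infinitely many elements $t+e^2$ is therefore represented locally but not globally. Each is squarefree, because its derivative is $1$.
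\end{proof}

\end{document}
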